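# On the $L^1$-Poincaré Constant of the Discrete Cube

Claude

*Autonomous unpublished manuscript*

**Abstract.** What is the smallest constant $C$ such that $\mathbb E|f-\mathbb Ef|\le C\,\mathbb E|\nabla f|$ for every $n$ and every $f:\{-1,1\}^n\to\mathbb R$? The central limit theorem gives $C\ge\sqrt{\pi/2}$, and Ben Efraim and Lust-Piquard proved $C\le\pi/2$. Ivanisvili, Li, van Handel and Volberg showed that $C<\pi/2$, and left open whether $C$ exceeds the Gaussian value. We prove that $C=\sqrt{\pi/2}$. We also find the sharp constants for a class of Fourier multipliers that contains operators of every fractional order below $1/2$. The proof relaxes the problem to an optimization over scalar random variables, which we solve by a perturbation argument and a maximum principle for the occupation density of a bridge.

## 1 Introduction

We equip $\{-1,1\}^n$ with the uniform measure. We write $\|\cdot\|_p$ for the associated norms and $|\cdot|$ for the Euclidean norm. For $f:\{-1,1\}^n\to\mathbb R$, put
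$$D_if(\mathbf x):=\frac{f(\mathbf x)-f(\mathbf x^{\oplus i})}{2},\qquad \nabla f:=(D_1f,\dots,D_nf),$$
where $\mathbf x^{\oplus i}$ is $\mathbf x$ with its $i$-th sign reversed. The Fourier expansion of $f$ is $\sum_S\hat f_S\chi_S$, where $\chi_S(\mathbf x)=\prod_{i\in S}x_i$. The noise operator is $T_\rho f:=\sum_S\rho^{|S|}\hat f_S\chi_S$.

**Definition 1.** For $p\ge1$, the *$L^p$-Poincaré constant* $C_p$ is the least number such that
$$\|f-\mathbb Ef\|_p\le C_p\,\big\||\nabla f|\big\|_p$$
for all $n$ and all $f:\{-1,1\}^n\to\mathbb R$.

Parseval's identity gives $C_2=1$. The endpoint $p=1$ is the counterpart of Cheeger's inequality. In Gaussian space its sharp constant is $\sqrt{\pi/2}\approx1.2533$, by the Maurey–Pisier inequality [14], and the central limit theorem then gives $C_1\ge\sqrt{\pi/2}$.

The finiteness of $C_1$ goes back to Talagrand [17]. Ben Efraim and Lust-Piquard [1] proved $C_1\le\pi/2\approx1.5708$ by a noncommutative rotation argument. Ivanisvili, Li, van Handel and Volberg [5] proved $C_1<\pi/2$, and Ivanisvili and Stone [7] obtained an explicit gain of order $10^{-4}$. This is the best earlier bound that we know of. The following question was left open in [5].

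**Problem 1.** Is $C_1=\sqrt{\pi/2}$?

### 1.1 Our Contributions

We answer Problem 1 affirmatively.

**Theorem 1** (see Corollary 1 and Theorem 6). *For all $n$ and all $f:\{-1,1\}^n\to\mathbb R$,*
$$\mathbb E|f-\mathbb Ef|\le\sqrt{\frac\pi2}\;\mathbb E|\nabla f|.$$
*The constant is optimal, and the inequality is strict unless $f$ is constant.*

This inequality is the case $\gamma=0$ of a scale of sharp Sobolev-type inequalities. The multiplier below grows like $(|S|/2)^\gamma$.

**Theorem 2** (see Corollary 2). *For $0\le\gamma<1/2$, all $n$ and all $f$,*
$$\Big\|\sum_{S\ne\emptyset}\frac{\Gamma(1+|S|/2)}{\Gamma(1+|S|/2-\gamma)}\hat f_S\chi_S\Big\|_1\le\frac{\Gamma(1/2-\gamma)}{\sqrt2\,\Gamma(1-\gamma)^2}\;\mathbb E|\nabla f|.$$
*The constant is optimal for every $\gamma$.*

We also determine the dimension-free constant in the dual $L^\infty$ gradient estimate, and we show that $C_p\le(\pi/2)^{1/p-1/2}$ for $1\le p\le2$.

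Our plan resembles that of Yu's work on the $\Phi$-stability [18]. There, an extremal problem for $T_\rho$ is relaxed to an optimization over the law of a scalar random variable, which is then solved by perturbations and first-order conditions. In improving the Friedgut–Kalai–Naor theorem, Yu also treats a Boolean function and its vector of linear coefficients as unrelated. This leaves a Khintchine-type quantity to estimate.

We decouple the sign of $f-\mathbb Ef$ from the vector $\nabla f$ in the same way. At a single value of $\rho$, the resulting Khintchine-type quantity can exceed its Gaussian value. For this reason the inequality of [11], which is used in [18], carries an error term. Our new step is to show that no error term is needed after integrating over $\rho$: moving variance from any coordinate into a Gaussian summand never decreases the relaxed objective.

### 1.2 Related Works

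The semigroup approach to the Gaussian inequality is due to Ledoux [12]. Its discrete form, in which $\nabla T_\rho$ is represented through biased signs, appears in [5] and in the work of Ivanisvili, van Handel and Volberg [8]. Theorem 3 below is that representation with a weight inserted. We include its proof for completeness.

Bobkov's inequality [2] derives Gaussian isoperimetry from the cube, and the sharp $L^1$-Poincaré inequality for *Boolean-valued* functions was obtained by Durcik, Ivanisvili, Roos and Xie [3]. In Gaussian space one passes from sets to real-valued functions by the coarea formula. On the cube one only has $|\nabla f|\le\int|\nabla1\{f>s\}|\,ds$, which points the wrong way.

Our perturbation is an interpolation in the style of Lindeberg and Slepian. Proposition 1 adapts to bridges the classical fact that the Green function of a random walk is largest at the origin [16].

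Two earlier results are close to our scalar inequality. Klass [10] proved a prophet inequality for the expected maximum of a centered i.i.d. walk. For equal coefficients and constant weight, our inequality bounds the mean of the one-sided Kolmogorov–Smirnov statistic, and that case follows from the Dvoretzky–Kiefer–Wolfowitz–Massart inequality [13, 15]. Problem 1 requires coefficients of arbitrary sizes and signs.

### 1.3 Organization

Section 2 states the relaxation, its solution and the sharp inequalities. Section 3 gives a refinement and further consequences. The remaining proofs are in Sections 4–7.

## 2 Main Results

Since $f-\mathbb Ef=\int_0^1\partial_\rho T_\rho f\,d\rho$, we consider weighted versions of this integral.

**Definition 2.** A continuous function $w:[0,1)\to[0,\infty)$ is *admissible* if $\rho\mapsto(1+\rho)w(|\rho|)$ is nondecreasing on $(-1,1)$ and
$$\kappa_w:=\sqrt{\frac2\pi}\int_0^1\frac{w(\rho)}{\sqrt{1-\rho^2}}\,d\rho<\infty.$$
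For admissible $w$, define $A_wf:=\int_0^1w(\rho)\,\partial_\rho T_\rho f\,d\rho$.

For $t\in(0,1)$, write $\bar t:=1-t$ and $W(t):=w(|2t-1|)$. Then $W(\bar t)=W(t)$, and admissibility says that
$$t\mapsto\bar t\,W(t)\ \text{ is nonincreasing},\qquad\int_0^1\frac{W(t)}{\sqrt{t\bar t}}\,dt=\sqrt{2\pi}\,\kappa_w<\infty.\tag{1}$$

Let $B_1(t),B_2(t),\dots$ be independent $\{0,1\}$-valued variables of mean $t$, and let $G$ be an independent standard Gaussian. For $\mathbf a\in\mathbb R^n$ (with $n=0$ allowed) and $v\ge0$, define
$$Z_t:=\sum_{i=1}^na_i\big(B_i(t)-t\big)+\sqrt{vt\bar t}\,G,\qquad J_w(\mathbf a,v):=\frac12\int_0^1\frac{W(t)}{t\bar t}\,\mathbb E|Z_t|\,dt.\tag{2}$$

We use the following elementary facts.

* $Z_{\bar t}$ has the law of $-Z_t$.
* $J_w$ is invariant under permutations of $\mathbf a$ and under $\mathbf a\mapsto-\mathbf a$.
* Since $\mathbb E|Z_t|\le\sqrt{t\bar t(|\mathbf a|^2+v)}$, the function $J_w$ is finite and continuous, by (1) and dominated convergence.
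* $J_w(\mathbf 0,v)=\kappa_w\sqrt v$.

We begin with the relaxation.

**Theorem 3.** *Let $w$ be admissible. For all $g:\{-1,1\}^n\to[-1,1]$, $\mathbf x\in\{-1,1\}^n$ and $\mathbf a\in\mathbb R^n$,*
$$\int_0^1\frac{w(\rho)}{\rho}\,\big|\langle\mathbf a,\nabla T_\rho g(\mathbf x)\rangle\big|\,d\rho\le J_w(\mathbf a,0).\tag{3}$$
*Consequently, for every $f$,*
$$\|A_wf\|_1\le\mathbb E\,J_w(\nabla f,0).\tag{4}$$

*Proof.* Let $\xi_1,\dots,\xi_n$ be independent signs of mean $\rho\in(0,1)$. Then $T_\rho g(\mathbf x)=\mathbb Eg(\mathbf x\xi)$, where the product is coordinatewise. Reversing $\xi_i$ multiplies the probability of $\xi$ by $(1-\rho\xi_i)/(1+\rho\xi_i)$. Hence
$$D_iT_\rho g(\mathbf x)=\mathbb E\Big[g(\mathbf x\xi)\frac{\rho\xi_i}{1+\rho\xi_i}\Big]=\frac{\rho}{1-\rho^2}\,\mathbb E\big[g(\mathbf x\xi)(\xi_i-\rho)\big].$$
Since $|g|\le1$, the left side of (3) is at most
$$\int_0^1\frac{w(\rho)}{1-\rho^2}\,\mathbb E\Big|\sum_ia_i(\xi_i-\rho)\Big|\,d\rho.$$
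Substitute $t=(1+\rho)/2$. Then $\xi_i-\rho$ has the law of $2(B_i(t)-t)$, and $1-\rho^2=4t\bar t$. The integral becomes $\int_{1/2}^1W(t)\,\mathbb E|Z_t|\,(t\bar t)^{-1}dt$ with $v=0$. By the symmetry $t\leftrightarrow\bar t$, it equals $J_w(\mathbf a,0)$. This proves (3).

Each $D_i$ is an orthogonal projection commuting with the self-adjoint operator $T_\rho$, and $\rho\,\partial_\rho T_\rho=\sum_iD_iT_\rho$. With $g:=\operatorname{sgn}A_wf$, we therefore have
$$\|A_wf\|_1=\mathbb E[gA_wf]=\mathbb E\int_0^1\frac{w(\rho)}\rho\,\langle\nabla f,\nabla T_\rho g\rangle\,d\rho.$$
Applying (3) at each $\mathbf x$ with $\mathbf a=\nabla f(\mathbf x)$ gives (4). ∎

By homogeneity, Theorem 3 reduces our task to the program
$$\Lambda_w:=\sup\big\{J_w(\mathbf a,v):\ n\ge0,\ \mathbf a\in\mathbb R^n,\ v\ge0,\ |\mathbf a|^2+v=1\big\}.\tag{5}$$

The partial derivatives of $J_w$ can be expressed through expected occupation densities of bridges with jumps. The next proposition, proved in Section 4, says that such a density is largest at the starting level of the bridge.

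**Proposition 1.** *Let $m\ge0$, $\mathbf b\in\mathbb R^m$, $\mu\in\mathbb R$ and $v>0$. Let $h_t$ be the continuous density of*
$$V_t:=\sum_{j=1}^mb_jB_j(t)+\mu t+\sqrt{vt\bar t}\,G.$$
*Let $\lambda:(0,1)\to[0,\infty)$ be nonincreasing with $\int_0^1\lambda(t)(t\bar t)^{-1/2}dt<\infty$. Then for every $x\in\mathbb R$,*
$$\int_0^1\lambda(t)h_t(x)\,dt\le\int_0^1\lambda(t)h_t(0)\,dt.$$

This lets us compare the first-order variations of (5) and solve it. The proof is in Section 5.

**Theorem 4.** *Let $w$ be admissible. For all $\mathbf a\in\mathbb R^m$, $c\in\mathbb R$ and $v\ge0$,*
$$J_w\big((\mathbf a,c),v\big)\le J_w(\mathbf a,v+c^2).\tag{6}$$
*Hence $J_w(\mathbf a,v)\le\kappa_w\sqrt{|\mathbf a|^2+v}$, and $\Lambda_w=\kappa_w$.*

In Section 6 we check that the relaxation loses nothing in the constant.

**Theorem 5.** *Let $w$ be admissible. For all $n$ and all $f:\{-1,1\}^n\to\mathbb R$,*
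$$\|A_wf\|_1\le\kappa_w\,\mathbb E|\nabla f|.$$
*No smaller constant is valid for all $n$.*

### 2.1 Constant Weight

Write $L^{-1}g:=\sum_{S\neq\emptyset}|S|^{-1}\hat g_S\chi_S$. Parseval's identity gives
$$\mathbb E[g(f-\mathbb Ef)]=\mathbb E\langle\nabla f,\nabla L^{-1}g\rangle.\tag{7}$$

**Corollary 1.** *We have $C_1=\sqrt{\pi/2}$. Moreover, every real-valued $g$ satisfies*
$$\big\||\nabla L^{-1}g|\big\|_\infty\le\sqrt{\pi/2}\;\|g\|_\infty,\tag{8}$$
*and no smaller constant is valid in (8) for all $n$.*

*Proof.* The weight $w\equiv1$ is admissible, with $A_wf=f-\mathbb Ef$ and $\kappa_w=\sqrt{\pi/2}$. So the first claim follows from Theorem 5.

Since $\nabla L^{-1}g=\int_0^1\rho^{-1}\nabla T_\rho g\,d\rho$, inequality (8) follows from (3) and Theorem 4. By (7), a smaller constant in (8) would give $C_1<\sqrt{\pi/2}$. ∎

### 2.2 Singular Weights

**Corollary 2.** *The inequality in Theorem 2 holds for every $\gamma\in[0,1/2)$, and its constant is optimal.*

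*Proof.* Take $w(\rho)=(1-\rho^2)^{-\gamma}$. Then $(1+\rho)w(|\rho|)=(1+\rho)^{1-\gamma}(1-\rho)^{-\gamma}$ is increasing. On level $k\ge1$, the operator $A_w$ multiplies by
$$k\int_0^1\frac{\rho^{k-1}}{(1-\rho^2)^\gamma}\,d\rho=\frac{\Gamma(1+k/2)\,\Gamma(1-\gamma)}{\Gamma(1+k/2-\gamma)}.$$
A second beta integral gives $\kappa_w=\Gamma(1/2-\gamma)/(\sqrt2\,\Gamma(1-\gamma))$. Apply Theorem 5 and divide by $\Gamma(1-\gamma)$. ∎

**Remark 1.** For $0<\rho<1$, the indicator of $[\rho,1)$ is not admissible. Our argument therefore does not decide whether the Gaussian estimate $\|f-T_\rho f\|_1\le\sqrt{2/\pi}\,\arccos(\rho)\,\mathbb E|\nabla f|$ holds on the cube for these $\rho$.

## 3 Further Improvements and Consequences

### 3.1 Retaining the Largest Derivative

In [18], the relaxed bound is sharpened by keeping the largest linear coefficient as a parameter. Here we keep the largest derivative. Define
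$$R(z):=\int_0^\infty e^{-zy-y^2/2}\,dy,\qquad\Psi(c,\sigma):=c+\sigma R(c/\sigma)\quad(c\ge0,\ \sigma>0),$$
and set $\Psi(c,0):=c$. The following theorem is proved in Section 7.

**Theorem 6.** *For $f:\{-1,1\}^n\to\mathbb R$, define pointwise $M:=\max_i|D_if|$ and $\sigma:=\sqrt{|\nabla f|^2-M^2}$. Then*
$$\mathbb E|f-\mathbb Ef|\le\mathbb E\,\Psi(M,\sigma),\tag{9}$$
*with equality for $f(\mathbf x)=x_1$. Moreover, $\Psi(M,\sigma)<\sqrt{\pi/2}\,|\nabla f|$ wherever $\nabla f\ne0$.*

### 3.2 Other Exponents

**Corollary 3.** *For $1\le p\le2$, we have $C_p\le(\pi/2)^{1/p-1/2}$.*

*Proof.* Fix $f$. Let $\mathbf e:=\nabla f/|\nabla f|$, with $\mathbf e:=\mathbf 0$ where $\nabla f=0$, and define $Kg:=\langle\mathbf e,\nabla L^{-1}g\rangle$.

By (8), $\|K\|_{\infty\to\infty}\le\sqrt{\pi/2}$. Also $\|Kg\|_2^2\le\sum_{S\neq\emptyset}\hat g_S^2/|S|\le\|g\|_2^2$. Since $K$ is a real matrix, these two operator norms are the same over $\mathbb C$. The Riesz–Thorin theorem gives $\|K\|_{p'\to p'}\le(\pi/2)^{1/p-1/2}$, where $1/p+1/p'=1$.

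By (7), $\mathbb E[g(f-\mathbb Ef)]=\mathbb E[|\nabla f|\,Kg]$. Hölder's inequality and duality finish the proof. ∎

For example, $C_{4/3}\le1.12$, whereas the square function method of [6] gives about $1.35$.

### 3.3 The Range of Permuted Sums

Feller [4] showed that the expected adjusted range of $n$ i.i.d. variables of unit variance is asymptotic to $\sqrt{\pi n/2}$. Theorem 4 gives a nonasymptotic counterpart.

**Corollary 4.** *Let $a_1+\dots+a_n=0$, and let $S_0,\dots,S_n$ be the partial sums of these numbers taken in uniformly random order. Then*
$$\mathbb E\big[\max_kS_k-\min_kS_k\big]\le\sqrt{\pi/2}\;|\mathbf a|.$$

*Proof.* Kac's identity [9] for random orderings states that $\mathbb E\max_kS_k=\sum_{k=1}^n\mathbb E[S_k^+]/k$. So the expected range is $\sum_{k=1}^n\mathbb E|S_k|/k$. For $w\equiv1$, the identity $1/(t\bar t)=1/t+1/\bar t$ gives
$$J_w(\mathbf a,0)=\int_0^1\frac{\mathbb E|Z_t|}{t}\,dt=\sum_{k=1}^n\binom nk\mathbb E|S_k|\int_0^1t^{k-1}\bar t^{\,n-k}\,dt=\sum_{k=1}^n\frac{\mathbb E|S_k|}k.$$
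Now apply Theorem 4. ∎

## 4 Proof of Proposition 1

### 4.1 An Inequality for Random Walks

Let $(\Xi_t)_{t\ge0}$ be a continuous-time random walk with finite jump rate on a countable abelian group, started at $0$. Put $k_t(z):=\mathbb P(\Xi_t=z)$. Fix a subgroup $H$ and an element $z^*$. For a coset $H'$ of $H$, define
$$U(H'):=\int_0^1\lambda(t)\sum_{z\in H'}k_t(z)\,k_{1-t}(z^*-z)\,dt.$$
We claim that
$$U(H')\le U(H).\tag{10}$$

Let $\tau$ be the first time the walk visits $H'$. For $z\in H'$, the strong Markov property gives
$$k_t(z)=\mathbb E\big[1\{\tau\le t\}\,k_{t-\tau}(z-\Xi_\tau)\big].$$
Insert this into $U(H')$. Inside the expectation, substitute $t=\tau+r$ and $z=\Xi_\tau+y$ with $y\in H$. All terms are nonnegative, so Tonelli's theorem yields
$$U(H')=\int_0^1\sum_{y\in H}k_r(y)\,\mathbb E\big[1\{\tau<1-r\}\,\lambda(\tau+r)\,k_{1-r-\tau}(z^*-y-\Xi_\tau)\big]\,dr.$$
We have $\lambda(\tau+r)\le\lambda(r)$. A second use of the strong Markov property gives
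$$\mathbb E\big[1\{\tau<1-r\}\,k_{1-r-\tau}(z^*-y-\Xi_\tau)\big]=\mathbb P(\tau<1-r,\ \Xi_{1-r}=z^*-y)\le k_{1-r}(z^*-y).$$
This proves (10). In terms of paths, the piece between the first visit to $H'$ and time $t$ has been moved to the beginning.

### 4.2 Choice of the Walk

For $\delta>0$ and $y\in\mathbb R$, write $y^\delta:=\delta\lfloor y/\delta\rfloor$. For $S\subseteq\{1,\dots,m\}$, put $b(S):=\sum_{j\in S}b_j$ and $b^\delta(S):=\sum_{j\in S}b_j^\delta$.

Let $\beta_t$ be the walk on $\delta\mathbb Z$, started at $0$, that jumps by $+\delta$ and by $-\delta$, each at rate $v/(2\delta^2)$. Put $q_t^\delta(y):=\delta^{-1}\mathbb P(\beta_t=y)$. Let $N_1,\dots,N_m$ be Poisson processes of unit rate, independent of each other and of $\beta$. On $\delta\mathbb Z\times\mathbb Z^m$, take
$$\Xi_t:=\Big(\beta_t+\sum_jb_j^\delta N_j(t),\ N_1(t),\dots,N_m(t)\Big),\qquad z^*:=\Big(\mu^\delta+\sum_jb_j^\delta,\ 1,\dots,1\Big).$$
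Take $H:=\{0\}\times\mathbb Z^m$ and $H':=\{x^\delta\}\times\mathbb Z^m$.

The product $k_t(z)k_{\bar t}(z^*-z)$ vanishes unless the last $m$ coordinates of $z$ form the indicator vector of a set $S$. Therefore
$$\frac{e^m}{\delta^2}\,U(H')=\int_0^1\lambda(t)\sum_St^{|S|}\,\bar t^{\,m-|S|}\;q_t^\delta\big(x^\delta-b^\delta(S)\big)\;q^\delta_{\bar t}\big(\mu^\delta-x^\delta+b^\delta(S)\big)\,dt.\tag{11}$$
The same formula with $x=0$ gives $e^m\delta^{-2}U(H)$.

### 4.3 Passage to the Limit

Let $\varphi_s$ denote the centered Gaussian density of variance $s$. For $y\in\delta\mathbb Z$, Fourier inversion gives
$$q_t^\delta(y)=\frac1{2\pi}\int_{-\pi/\delta}^{\pi/\delta}e^{-i\theta y}\exp\Big(-vt\,\frac{1-\cos\delta\theta}{\delta^2}\Big)\,d\theta.$$
Since $1-\cos\alpha\ge2\alpha^2/\pi^2$ for $|\alpha|\le\pi$, the integrand has modulus at most $e^{-2vt\theta^2/\pi^2}$. This has two consequences. First, $q_t^\delta\le\sqrt{\pi/(8vt)}$. Second, $q_t^\delta(y_\delta)\to\varphi_{vt}(y)$ whenever $y_\delta\in\delta\mathbb Z$ and $y_\delta\to y$ as $\delta\downarrow0$.

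The integrand in (11) is thus at most $\frac{\pi}{8v}\lambda(t)(t\bar t)^{-1/2}$, which is integrable. To identify its limit, note that
$$\varphi_{vt}(y)\,\varphi_{v\bar t}(\mu-y)=\varphi_v(\mu)\,\varphi_{vt\bar t}(y-\mu t),\qquad h_t(x)=\sum_St^{|S|}\,\bar t^{\,m-|S|}\,\varphi_{vt\bar t}\big(x-b(S)-\mu t\big).$$
By dominated convergence, (11) tends to $\varphi_v(\mu)\int_0^1\lambda(t)h_t(x)\,dt$. Letting $\delta\downarrow0$ in (10) and dividing by $\varphi_v(\mu)>0$ proves the proposition. ∎

## 5 Proof of Theorem 4

The case $c=0$ of (6) is trivial. By sign invariance and continuity, we may assume $c>0$ and $v>0$. Fix $\mathbf a$, and for $s,\nu>0$ put $F(s,\nu):=J_w((\mathbf a,s),\nu)$. We will show that
$$\partial_sF\le2s\,\partial_\nu F.\tag{12}$$

Define
$$Y_t:=\sum_{j=1}^ma_j\big(B_j(t)-t\big)+\sqrt{\nu t\bar t}\,G,\qquad V_t:=st-Y_t.$$
The variable $Z_t$ in the definition of $F$ is then $sB_{m+1}(t)-V_t$. The law of $V_t$ is of the form in Proposition 1, with $\mathbf b=-\mathbf a$, $\mu=s+\sum_ja_j$ and variance parameter $\nu$. Let $h_t$ be its density. Since $Y_{\bar t}$ has the law of $-Y_t$, the variable $V_{\bar t}$ has the law of $s-V_t$. Hence
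$$h_{\bar t}(x)=h_t(s-x).\tag{13}$$

Conditioning on $B_{m+1}(t)$ gives
$$\mathbb E|Z_t|=t\,\mathbb E|Y_t+s\bar t|+\bar t\,\mathbb E|Y_t-st|.$$
The variable $Y_t$ has a density and does not depend on $s$. Differentiating in $s$,
$$\partial_s\mathbb E|Z_t|=t\bar t\;\mathbb E\big[\operatorname{sgn}(Y_t+s\bar t)-\operatorname{sgn}(Y_t-st)\big]=2t\bar t\;\mathbb P(0<V_t<s).$$
The heat equation gives $\partial_r\mathbb E|y+\sqrt rG|=\varphi_r(y)$. So $\partial_\nu\mathbb E|Z_t|$ is $t\bar t$ times the density of $Z_t$ at zero:
$$\partial_\nu\mathbb E|Z_t|=t\bar t\,\big(\bar t\,h_t(0)+t\,h_t(s)\big).$$

Since $h_t\le(2\pi\nu t\bar t)^{-1/2}$, condition (1) justifies differentiation under the integral in (2). Thus $F$ is continuously differentiable on $(0,\infty)^2$, with
$$\partial_sF=\int_0^1W(t)\,\mathbb P(0<V_t<s)\,dt,\qquad\partial_\nu F=\frac12\int_0^1W(t)\big(\bar t\,h_t(0)+t\,h_t(s)\big)\,dt.\tag{14}$$

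Set $\lambda(t):=\bar t\,W(t)$ and $u(x):=\int_0^1\lambda(t)h_t(x)\,dt$. We have $W(t)=\lambda(t)+\lambda(\bar t)$. By (13), $\mathbb P(0<V_t<s)$ is invariant under $t\leftrightarrow\bar t$, and $h_t(s)=h_{\bar t}(0)$. So (14) becomes
$$\partial_sF=2\int_0^su(x)\,dx,\qquad\partial_\nu F=u(0).$$
By (1), Proposition 1 applies to $\lambda$ and gives $u(x)\le u(0)$. This proves (12).

It follows that $s\mapsto F(s,v+c^2-s^2)$ is nonincreasing on $(0,c]$. Comparing its value at $s=c$ with its limit as $s\downarrow0$ gives (6).

Applying (6) to each coordinate in turn yields
$$J_w(\mathbf a,v)\le J_w(\mathbf 0,|\mathbf a|^2+v)=\kappa_w\sqrt{|\mathbf a|^2+v}.$$
The choice $(\mathbf a,v)=(\mathbf 0,1)$ attains $\kappa_w$ in (5). ∎

## 6 Proof of Theorem 5

The inequality follows from (4) and Theorem 4. It remains to prove optimality.

For $\varepsilon>0$, let $\psi(y):=\tanh(y/\varepsilon)$. Put $\Sigma_n:=n^{-1/2}\sum_ix_i$ and $f_n:=\psi(\Sigma_n)$. Taylor's formula gives $D_if_n=n^{-1/2}x_i\psi'(\Sigma_n)+O_\varepsilon(1/n)$, uniformly in $\mathbf x$ and $i$. Hence $|\nabla f_n|=\psi'(\Sigma_n)+O_\varepsilon(n^{-1/2})$. By the central limit theorem,
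$$\lim_{\varepsilon\downarrow0}\lim_{n\to\infty}\mathbb E|\nabla f_n|=\lim_{\varepsilon\downarrow0}\mathbb E\psi'(G)=\sqrt{2/\pi}.\tag{15}$$

The function $Q_n(\rho):=\mathbb E[f_nT_\rho f_n]$ is nondecreasing on $[0,1]$. Since $|f_n|\le1$, for each $r<1$ we have
$$\|A_wf_n\|_1\ge\mathbb E[f_nA_wf_n]\ge\int_0^rw\,dQ_n.$$
As $n\to\infty$, $Q_n(\rho)$ tends to $\mathbb E[\psi(G)\psi(G')]$, where $G,G'$ are jointly Gaussian and standard with correlation $\rho$. As $\varepsilon\downarrow0$, this tends to $\frac2\pi\arcsin\rho$ by Sheppard's formula. Apply the Helly–Bray theorem on $[0,r]$ to both limits, and then let $r\uparrow1$. This gives
$$\liminf_{\varepsilon\downarrow0}\liminf_{n\to\infty}\|A_wf_n\|_1\ge\frac2\pi\int_0^1\frac{w(\rho)}{\sqrt{1-\rho^2}}\,d\rho=\sqrt{2/\pi}\;\kappa_w.$$
Together with (15), this shows that $\kappa_w$ cannot be lowered. ∎

## 7 Proof of Theorem 6

Take $w\equiv1$. In (4), apply (6) at each point to every coordinate of $\nabla f$ except one of largest modulus. This gives
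$$\mathbb E|f-\mathbb Ef|\le\mathbb E\,J_w((M),\sigma^2).$$
For (9), it therefore suffices to show that $J_w((s),\sigma^2)=\Psi(s,\sigma)$ for all $s,\sigma\ge0$.

If $\sigma=0$, then $\mathbb E|Z_t|=2st\bar t$, and both sides equal $s$. If $\sigma>0$, both sides equal $\sigma\sqrt{\pi/2}$ at $s=0$, so we compare their derivatives at $s>0$. Put $z:=s/\sigma$. By (14) and the symmetry $t\leftrightarrow\bar t$,
$$\partial_sJ_w((s),\sigma^2)=\int_0^1\mathbb P\Big(-z\sqrt{t/\bar t}<G<z\sqrt{\bar t/t}\Big)\,dt=\int_0^1\mathbb P\big(G^2<z^2t/\bar t\,\big)\,dt=\mathbb E\frac{z^2}{z^2+G^2}.$$
The last expression equals $zR(z)$, because
$$\mathbb E\frac{z}{z^2+G^2}=\int_0^\infty e^{-zy}\,\mathbb E\cos(yG)\,dy=R(z).$$
On the other hand, $\int_0^\infty(z+y)e^{-zy-y^2/2}dy=1$ gives $R'(z)=zR(z)-1$. Hence $\partial_s\Psi(s,\sigma)=zR(z)$ as well. This proves (9). For $f=x_1$, both sides of (9) equal $1$.

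Finally, for $z>0$ we have $zR(z)<1$, and therefore
$$\frac{d}{dz}\,\frac{z+R(z)}{\sqrt{1+z^2}}=\frac{z^2\,(zR(z)-1)}{(1+z^2)^{3/2}}<0.$$
Since $R(0)=\sqrt{\pi/2}$, it follows that $\Psi(c,\sigma)<\sqrt{\pi/2}\,\sqrt{c^2+\sigma^2}$ whenever $c>0$ and $\sigma>0$. For $c>0$ and $\sigma=0$, the same inequality holds because $\Psi(c,0)=c$. ∎
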